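\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\ve}{\varepsilon}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\UU}{\overline U}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\tr}{tr}

\title{Stable cusp formation for nonlocal transport systems in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Camassa--Holm (Euler--Poincar\'e) equation on $\R^d$, $d\ge2$, forms $C^{3/5}$ cusps from open sets of smooth data, with no symmetry assumption. The first singularity occurs at a single point, the H\"older exponent is sharp, and the solution approaches an explicit self-similar profile. This is a special case of a theorem for nonlocal transport systems in any dimension. The exponent is $(2p-1)/(2p+1)$, where $p$ is read off from the principal symbol; the $C^{7/9}$ cusp of the Novikov equation is the case $d=1$, $p=4$. The obstacle in several dimensions is a singular integral that is as large as the Riccati term driving the blow-up. We show that, along a transported foliation, it reduces to a local term up to an error that is integrable in time. As an application, every global solution of the Camassa--Holm equation on $\R^d$ can be turned into a cusp-forming one by a perturbation of its data that is small in all Sobolev norms. Hence blow-up occurs on an open dense set of smooth data.
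\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the first singularity of smooth solutions to nonlocal transport systems on $\R^d$. The principal example is the $d$-dimensional Camassa--Holm equation
\begin{equation}\label{EP}
\partial_t m+(u\cdot\nabla)m+(\nabla u)^Tm+m\dv u=0,\qquad m=(1-\Delta)u,\qquad u(0)=u_0,
\end{equation}
for a vector field $u$. It is also called the Euler--Poincar\'e or EPDiff equation \cite{HMR}, and it describes geodesics of the right-invariant $H^1$ metric on the diffeomorphism group.

In one dimension the geometry of nonlocal wave breaking is well understood. Kim, Kwon and Yoon \cite{KKY} proved stable formation of $C^{3/5}$ cusps for the Camassa--Holm equation, and Kim and Kwon \cite{KK} followed these cusps past the breaking time. Kim, Koo, Kwon and Shim \cite{KKKS} obtained stable $C^{7/9}$ cusps for the Novikov equation and asked which features of an equation select the exponent. For that equation see also the local expansions in \cite{HLY} and the breaking criterion in \cite{LLY}. Armstrong, Chen, Huang and Shen \cite{ACHS} found the exponent $(2-\lambda)/(2+\lambda)$ for two families with Riccati coefficient $\lambda$. Kim, Kwon and Shim \cite{KKS} treated a large class containing the Camassa--Holm, regularized Burgers and Fornberg--Whitham equations.

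Much less is known when $d\ge2$. The blow-up problem for \eqref{EP} was raised by Chae and Liu \cite{CL}. Radial blow-up solutions were found by Li, Yu and Zhai \cite{LYZ} and by Bauer, Preston and Valletta \cite{BPV}; see \cite{LuYZ} for recent work in the plane. To our knowledge, the shape and sharp regularity of a singularity of \eqref{EP} have not been determined for any open set of data in dimension $d\ge2$. For compressible Euler flow, which is local, such a description is available \cite{Chr,BSV}.

The difficulty appears when one differentiates the velocity form of \eqref{EP}:
\[
(\partial_t+u\cdot\nabla)\nabla u+(\nabla u)^2=-\nabla(1-\Delta)^{-1}\dv Q(\nabla u)+\text{lower order terms},
\]
where $Q$ is quadratic. If $d=1$, the operator on the right is the identity plus a smoothing operator, and conservation laws bound the nonlocal part. If $d\ge2$, it is a singular integral, unbounded on $L^\infty$, and its argument is as large as $(\nabla u)^2$. Moreover, the conserved $H^1$ norm gives no pointwise bound. We overcome this for a class of systems that contains both \eqref{EP} and the Novikov equation.

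\subsection{Reformulation as a nonlocal transport system}

Let $d,n\ge1$, and let $p\ge2$ be real. For $u(t,\cdot):\R^d\to\R^n$ consider
\begin{equation}\label{sys}
\partial_tu+(V(u)\cdot\nabla)u=-P,\qquad (1-\Delta)P=\dv Q(u,\nabla u)+R(u,\nabla u).
\end{equation}
Here $\nabla u=(\partial_ku_i)$ and $Q$ are $n\times d$ matrices, and $\dv$ acts on rows. The map $V:\R^n\to\R^d$ is smooth with $V(0)=0$. The maps $Q$ and $R$ vanish at $(0,0)$ and are polynomials in $\nabla u$, with coefficients smooth in $u$ and
\[
\deg Q\le2,\qquad \deg R\le 1+p/2 .
\]
Let $Q_2$ be the part of $Q$ of degree two. For $\nu\in\R^d\setminus\{0\}$ and $a\in\R^n$ put
\[
\ell=\ell(u,\nu):=V'(u)^T\nu,\qquad \Gamma(a):=|\nu|^{-2}Q_2(u,a\otimes\nu)\nu-(\ell\cdot a)a .
\]
We assume throughout that there is a smooth, nowhere vanishing $\omega=\omega(u,\nu)\in\R^n$ such that
\begin{equation}\label{struct}
\Gamma(a)\in\R\omega\quad\text{for all }a\in\R^n,\qquad \Gamma(\omega)=-\frac1p(\ell\cdot\omega)\,\omega .
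\end{equation}
There are three examples to keep in mind.

(a) With $G=\nabla u$, a direct computation shows that \eqref{EP} is \eqref{sys} with $V(u)=u$ and
\[
Q=G^2+GG^T-G^TG-(\tr G)G+\tfrac12|G|^2I,\qquad R=G^Tu+(\tr G)u .
\]
Then $\Gamma(a)=-\frac12|a|^2\nu$, so \eqref{struct} holds with $\omega=\nu$ and $p=2$.

(b) The Novikov equation is the case $d=n=1$, $V=u^2$, $Q=u^3+\frac32uu_x^2$, $R=\frac12u_x^3$. Here $\omega=1$ and $p=4$.

(c) For $n=1$, $Q=(1-\frac1p)|\nabla u|^2V'(u)^T$ and $R=0$, condition \eqref{struct} holds with $\omega=1$. Thus every $p\ge2$ occurs in every dimension.

We work in the Fr\'echet space $H^\infty=\bigcap_sH^s(\R^d;\R^n)$. For $s>d/2+1$ the map $u\mapsto P$ is locally Lipschitz on $H^s$, and $\|P\|_{H^s}\le C(\|u\|_{W^{1,\infty}})\|u\|_{H^s}$. The standard energy method therefore gives a unique maximal solution $u\in C^1([0,T_*);H^\infty)$, depending continuously on $u_0$. If $T_*<\infty$, then $\|u(t)\|_{W^{1,\infty}}$ is unbounded.

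\subsection{Self-similar profiles}

Write $x=(x_1,y)\in\R\times\R^{d-1}$; when $d=1$ the variable $y$ is omitted. Set
\[
\gamma:=\frac{2p-1}{2p+1}.
\]
Given $c>0$ and a positive definite quadratic form $q$ on $\R^d$, define $\UU=\UU_{c,q}:\R^d\to\R$ by
\begin{equation}\label{prof}
\UU(\xi,\eta)=\int_0^\sigma\big(c+q(\sigma',\eta)\big)^{p-1}d\sigma',\qquad\text{where}\quad \xi=\int_0^\sigma\big(c+q(\sigma',\eta)\big)^{p}d\sigma' .
\end{equation}
In Section~\ref{sec2} we check that these functions generate self-similar solutions of the Hunter--Saxton-type equation
\begin{equation}\label{HS}
\partial_t\partial_1\mathsf u+\mathsf u\,\partial_1^2\mathsf u+\tfrac1p(\partial_1\mathsf u)^2=0 .
\end{equation}

\subsection{Assumptions on the initial data}

We superpose a short pulse on a background of any size. Let $v\in H^\infty$ satisfy the genuine nonlinearity condition $\ell\cdot\omega\ne0$ at $(v(0),e_1)$. Let $\omega_0$ be the multiple of $\omega(v(0),e_1)$ with $\ell(v(0),e_1)\cdot\omega_0=1$. For \eqref{EP} every $v$ is allowed and $\omega_0=e_1$. For the Novikov equation the condition is $v(0)\ne0$.

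Let $f\in C_c^\infty(\R^d)$ be any function such that $\partial_1f$ attains its minimum at exactly one point, with nondegenerate Hessian there. Put
\begin{equation}\label{data}
u_0^\ve(x):=v(x)+\ve^{p-\frac12}f\Big(\frac{x_1}{\ve^{p+\frac12}},\frac{y}{\ve^{\frac12}}\Big)\omega_0 .
\end{equation}
The function $f$ need not be symmetric or close to a self-similar profile.

\subsection{Main results}

We write $[\,\cdot\,]_{C^\alpha}$ for the H\"older seminorm, and $F_1\sim F_2$ when $F_1/F_2$ is bounded above and below by positive constants.

\begin{definition}\label{cusp}
A datum $u_0\in H^\infty$ \emph{forms a cusp} if $T_*<\infty$ and there are $x_*=(x_{*1},y_*)$ and $w_*\in\R^n\setminus\{0\}$ such that the following hold, with $\tau=T_*-t$.
\begin{enumerate}
\item[(i)] $\sup_{t<T_*}\|u(t)\|_{C^\gamma(\R^d)}<\infty$ and $|\nabla u(t,x)|\le C(1+|x-x_*|^{-2})$.
\item[(ii)] For each $\alpha\in(\gamma,1]$ and each open set $\Omega\ni x_*$,
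\[
[u(t)]_{C^\alpha(\Omega)}\sim\tau^{-\frac{(2p+1)\alpha-(2p-1)}2}\qquad\text{as }\tau\to0.
\]
\item[(iii)] The limit $u(T_*)$ exists and, for some $C_*>0$,
\[
u(T_*,x_*+\xi e_1)-u(T_*,x_*)=\sgn(\xi)|\xi|^\gamma\big(C_*w_*+o(1)\big)\qquad\text{as }\xi\to0 .
\]
\item[(iv)] There are $c$, $q$ and hypersurfaces $x_1=\Sigma_t(y)$, converging in $C^1_{\rm loc}$ to a hypersurface through $x_*$, such that, with $y=y_*+\tau^{1/2}\eta$,
\[
\tau^{\frac12-p}\Big(u\big(t,\Sigma_t(y)+\tau^{p+\frac12}\xi,y\big)-u\big(t,\Sigma_t(y),y\big)\Big)\longrightarrow\UU_{c,q}(\xi,\eta)\,w_*
\]
locally uniformly in $(\xi,\eta)\in\R^d$.
\end{enumerate}
The cusp is \emph{stable} if all data in a neighborhood of $u_0$ in $H^\infty$ form a cusp.
\end{definition}

\begin{theorem}\label{main}
Let $d\ge1$, let \eqref{sys} satisfy \eqref{struct}, and let $v,f$ be as above. There are $s\in\mathbb N$ and $\ve_0>0$ such that, for $0<\ve<\ve_0$, every $u_0\in H^\infty$ sufficiently close to $u_0^\ve$ in $H^s$ forms a cusp. The blow-up time is
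\[
T_*=\frac{p\,\ve}{\max(-\partial_1f)}+O(\ve^{7/5}).
\]
In particular, \eqref{EP} forms stable $C^{3/5}$ cusps in every dimension, with $[u(t)]_{C^\alpha}\sim\tau^{-(5\alpha-3)/2}$ for $\frac35<\alpha\le1$.
\end{theorem}

Thus the exponent depends only on the number $p$ in \eqref{struct}. It is independent of the dimension, the background and the lower order terms. For $d=1$, $p=4$ we recover the exponent $7/9$ and the rate $\tau^{-(9\alpha-7)/2}$ of \cite{KKKS}, although in a higher Sobolev norm.

The second theorem shows that these cusps occur arbitrarily near every global solution.

\begin{theorem}\label{generic}
Consider \eqref{EP} in any dimension. There is $F_0\in C_c^\infty(\R^d;\R^d)$ with the following property. If $\delta>0$ and the solution with datum $v_0\in H^\infty$ exists on $[0,1/\delta]$, then $v_0+\delta F_0(\cdot-x_0)$ forms a stable $C^{3/5}$ cusp for all sufficiently large $|x_0|$.

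Consequently, the data of global solutions are nowhere dense in $H^\infty$, and finite-time blow-up occurs on an open dense subset of $H^\infty$.
\end{theorem}

We do not claim that every first singularity of \eqref{EP} is of this type.

\subsection{Outline of the proof}

We transport a foliation $x_1=\varphi(t,z,y)$ by the flow and set $r=(\partial_z\varphi)^{1/p}$ and $\mu=\min r$. The singularity forms when $\mu$ reaches zero. For \eqref{HS}, $r$ is affine in time along characteristics. We show that this remains nearly true for \eqref{sys}, in $C^2$ with respect to the labels.

First, a weighted energy estimate bounds $k$ label derivatives of the solution by $\mu^{-A-k/2}$, where $A$ is large but independent of $k$. By interpolation, each derivative then costs little more than $\mu^{-1/2}$ pointwise.

Second, $|\nabla u|^p$ is uniformly locally integrable along lines transversal to the leaves. We use this to bound averages of the flux of $\nabla P+Q$ through a leaf, and the derivative bounds turn the averages into pointwise values. With $\nu$ the normal to the leaves, the outcome is
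\[
\nabla P=-|\nu|^{-2}(Q\nu)\otimes\nu+O(\mu^{-0.55}),
\]
whereas $Q$ has size $\mu^{-2}$. Finally, \eqref{struct} makes the leading local terms cancel in the second material derivative of $r$.

Several ingredients have well-known precedents. Collapsing foliations come from the work of Alinhac \cite{Al} and Christodoulou \cite{Chr} on hyperbolic equations, and the idea of letting high-order energies blow up is from \cite{Chr}. A rough energy bound is combined with interpolation in \cite{BSV}. Singular integrals are controlled through transported vector fields in Chemin's work on vortex patches \cite{Che}. In one dimension, desingularization by characteristic variables goes back to \cite{HS,BC}.

\medskip
\emph{Plan of the paper.} Section~\ref{sec2} treats the profiles. Section~\ref{sec3} sets up the bootstrap argument and deduces both theorems from it. Section~\ref{sec4} closes the bootstrap. The appendix proves a product estimate and verifies the hypotheses for the data \eqref{data}.

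\section{Construction of the self-similar profiles}\label{sec2}

\begin{proposition}
The function $\UU$ in \eqref{prof} is smooth. For fixed $\eta$, the ratio $\UU(\xi,\eta)/(\sgn(\xi)|\xi|^\gamma)$ has a positive limit as $|\xi|\to\infty$. Moreover, with $\tau=T_*-t$,
\[
\mathsf u=-pc\,\tau^{p-\frac12}\,\UU\big(x_1/\tau^{p+\frac12},y/\tau^{\frac12}\big)
\]
solves \eqref{HS}.
\end{proposition}

\begin{proof}
Since $\partial_\sigma\xi\ge c^p$, the map $(\sigma,\eta)\mapsto(\xi,\eta)$ is a diffeomorphism. As $|\sigma|\to\infty$, $\xi$ and $\UU$ are asymptotic to positive multiples of $\sgn(\sigma)|\sigma|^{2p+1}$ and $\sgn(\sigma)|\sigma|^{2p-1}$. This gives the first two claims.

Put $r=c\tau+q(z,y)$. On the curve $x_1(t)=\int_0^zr^p\,dz'$ we have $\mathsf u=-pc\int_0^zr^{p-1}dz'=\dot x_1$, so this curve is a characteristic. Along it $\partial_1\mathsf u=-pc/r$, whose time derivative is $-pc^2/r^2=-\frac1p(\partial_1\mathsf u)^2$.
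\end{proof}

For $d=1$ and $p=4$, the functions $-4c\,\UU$ are the profiles constructed in \cite{KKKS}.

\section{Stability estimates and proofs of the main theorems}\label{sec3}

\subsection{The transported foliation}

A \emph{foliation} is a function $\varphi(\zeta)$ of $\zeta=(z,y)\in\R^d$ with $\varphi-z\in H^\infty$ and $\partial_z\varphi>0$. It defines coordinates through $x=(\varphi(\zeta),y)$. Given a solution $u$ and an initial foliation $\varphi_0$, we transport the label $z$ by
\[
Dz=0,\qquad D:=\partial_t+V(u)\cdot\nabla .
\]
Then $z-x_1\in C^1([0,T_*);H^\infty)$. As long as $\partial_1z>0$, the level sets of $z$ are the leaves of a foliation $\varphi(t,\cdot)$.

We use the same letter for a function in either coordinate system. The symbols $\partial_j,\nabla$ denote derivatives in $x$. We write $Z=(Z_1,\dots,Z_d)$ for the derivatives in $\zeta$, and $Z'=(0,Z_2,\dots,Z_d)$. Put
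\begin{gather*}
h=Z_1\varphi,\qquad r=h^{1/p},\qquad \nu=e_1-Z'\varphi,\qquad \mu(t)=\inf r(t,\cdot),\\
a=\partial_1u,\qquad w=ra,\qquad g=\tfrac1p\,\ell(u,\nu)\cdot w .
\end{gather*}
Let $a^\perp$ be the component of $a$ orthogonal to $\omega(u,\nu)$. We have
\begin{equation}\label{frame}
Z_1=h\partial_1,\qquad \nabla=\nu\partial_1+Z',\qquad h\dv F=Z_1(F\cdot\nu)+\sum_{j\ge2}Z_j(hF_j)
\end{equation}
for any vector field $F$. In the coordinates $(t,\zeta)$ we have $D=\partial_t+V\cdot Z'$, so $DZ_i=Z_iD-(Z_iV)\cdot Z'$. Since $D\varphi=V_1$, it follows that $DZ_i\varphi=\ell\cdot Z_iu$. Hence
\begin{equation}\label{evol}
\begin{gathered}
Du=-P,\qquad Dr=g,\qquad D\nu_j=-\ell\cdot Z_ju\quad(j\ge2),\\
DZ_iu=-Z_iP-(Z_iV\cdot Z')u,\qquad D\nabla u=-\nabla u\,V'(u)\nabla u-\nabla P .
\end{gathered}
\end{equation}
Let $\Psi_t$ be the flow of $V\cdot Z'$ in $\zeta$-space; it preserves $z$. We write $\widehat F=F(t,\Psi_t(\zeta))$, so that $\partial_t\widehat F=\widehat{DF}$. A subscript $0$ on $r$, $g$ or $X$ denotes the initial value.

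We shall use one list of unknowns for pointwise estimates and another for energy estimates:
\[
X=(u,\nu,r,w,Zu),\qquad W=(u,\nu,\log r,r\nabla u).
\]
Note that $r\nabla u=w\otimes\nu+rZ'u$. Finally, set
\[
\cZ=\mu^{1/2}Z,\qquad \|F\|_*=\|F/r\|_{L^2(dx)},\qquad E_k=\sum_{|\alpha|=k}\|\cZ^\alpha W\|_*\quad(k\ge1).
\]

\subsection{Bootstrap argument}

\begin{definition}
Let $M\ge1$, $N\in\mathbb N$ and $0<\ve<1$. A pair $(u_0,\varphi_0)$ is an \emph{$(M,N,\ve)$-front} if the associated quantities satisfy:
\begin{enumerate}
\item[(F1)] $\min r=\ve$, we have $g\le-1/M$ at some minimum point of $r$, and $r\ge1/M$ for $|z|\ge M$.
\item[(F2)] $|X|+\ve^{1/2}|ZX|+\ve^{1/2}|a^\perp|+|Z^2r|+\ve|Z^2g|\le M$.
\item[(F3)] $E_k\le\ve^{-N/100}$ for $1\le k\le N$.
\item[(F4)] Let $T_0\le M\ve$ be the first $t>0$ for which $r+tg$ has a zero. There is a ball $B$ such that the Hessian satisfies $Z^2(r+T_0g)\ge M^{-1}I$ on $B$, and $r+T_0g\ge\ve/M$ outside $B$.
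\end{enumerate}
\end{definition}

The bootstrap assumptions are
\begin{subequations}\label{boot}
\begin{align}
|X|+|\cZ X|+|\cZ\log r|&\le K,\label{B1}\\
|\widehat g-g_0|&\le 1/(6M),\label{B2}\\
E_k&\le\mu^{-N/50}\qquad(1\le k\le N).\label{B3}
\end{align}
\end{subequations}
From now on $\theta:=0.55$.

\begin{proposition}[Bootstrap improvement]\label{Boot}
For each $M$ there are $K,A,N_0\ge1$, and for each $N\ge N_0$ there is $\ve_0>0$, with the following property. Let $(u_0,\varphi_0)$ be an $(M,N,\ve)$-front with $\ve\le\ve_0$. Then \eqref{boot} holds at $t=0$. If the solution and its foliation exist and satisfy \eqref{boot} on $[0,t_1]$, then \eqref{boot} holds there with the right-hand sides halved. Moreover, on $(0,t_1]$,
\begin{subequations}
\begin{align}
&-C\le\dot\mu\le-\tfrac1{2M}\ \text{a.e.},\qquad g\le-\tfrac1{2M}\ \text{where }r=\mu,\qquad r\ge\tfrac1{2M}\ \text{for }|z|\ge M,\label{Ca}\\
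&|a^\perp|\le C\mu^{-1/2},\qquad |\partial_tZ\Psi|\le C,\qquad |\partial_tZ^2\Psi|\le C\mu^{-1/2},\label{Cb}\\
&|Z^j\partial_t\widehat X|+|Z^j\partial_t^2\widehat r\,|\le C\mu^{-(j+1)\theta}\qquad(j=0,1,2),\label{Cc}\\
&|Z^j(\widehat r-r_0-tg_0)|\le C\ve^{2-(j+1)\theta}\qquad(j=0,1,2),\label{Cd}\\
&E_k(t)\le C_k(\ve/\mu)^A\textstyle\sum_{j\le k}E_j(0)\qquad\text{for every }k\ge1.\label{Ce}
\end{align}
\end{subequations}
Here $C$ depends only on $M,N$, and $C_k$ only on $M,k$.
\end{proposition}

Section~\ref{sec4} contains the proof.

\subsection{Proof of Theorem~\ref{main}}

The main point is the following consequence of Proposition~\ref{Boot}.

\begin{proposition}\label{frontcusp}
If $N\ge N_0(M)$ and $\ve$ is small enough in terms of $M,N$, then the datum of every $(M,N,\ve)$-front forms a cusp, and $|T_*-T_0|\le C(M,N)\ve^{1.45}$.
\end{proposition}

\begin{proof}
\emph{Step 1: continuation.} The quantities in \eqref{boot} are continuous in time, and \eqref{B1} gives $\partial_1z=r^{-p}\ge K^{-p}$. By Proposition~\ref{Boot} and a continuity argument, the foliation persists and \eqref{boot} holds on $[0,T_*)$. Then \eqref{Ca} gives $T_*\le2M\ve$. Since $\|u\|_{W^{1,\infty}}\le C/\mu$, we must have $\mu\to0$ as $t\to T_*$. Hence $\mu\sim\tau$.

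\emph{Step 2: the collapse is nondegenerate.} By \eqref{Cb}, $\Psi_t$ converges in $C^2$ to a diffeomorphism. By \eqref{Cc}, $\widehat X$ converges uniformly. Since $3\theta<2$, the formula
\begin{equation}\label{taylor}
\widehat r(t)=r_0+tg_0+\int_0^t(t-t')\,\partial_t^2\widehat r(t')\,dt'
\end{equation}
shows that $\widehat r(t)$ converges in $C^2$. Thus $X$, $g$, $Zr$ and $\varphi$ extend continuously to $t=T_*$, and $r(t)\to r(T_*)$ in $C^2_{\rm loc}$ and uniformly. Also $r\ge\frac12$ outside a compact set.

The function $\mu_0(t)=\min(r_0+tg_0)$ is concave, with $\mu_0(0)=\ve$ and $\mu_0(t)\le\ve-t/M$. Its slope is therefore at most $-1/M$. By \eqref{Cd} we have $|\mu_0(T_*)|\le C\ve^{1.45}$, so $|T_*-T_0|\le C\ve^{1.45}$. Using (F2) and \eqref{Cd} again,
\[
|\widehat r(T_*)-r_0-T_0g_0|\le C\ve^{1.45},\qquad |Z^2(\widehat r(T_*)-r_0-T_0g_0)|\le C\ve^{0.35}.
\]
By (F4), $\widehat r(T_*)$ is positive outside $B$ and uniformly convex on $B$. Its minimum is zero. Hence $r(T_*)$ has exactly one zero $\zeta_*=(z_*,y_*)$, and its quadratic Taylor polynomial $q$ there is positive definite.

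The minimum points of $r(t)$ converge to $\zeta_*$, so $c:=-g(T_*,\zeta_*)>0$ by \eqref{Ca}. In particular $w_*:=w(T_*,\zeta_*)\ne0$. At fixed $\zeta$, the derivative $\partial_tr=g-V\cdot Z'r$ is continuous and equals $-c$ at $(T_*,\zeta_*)$. Therefore
\begin{equation}\label{rexp}
r=c\tau+q(\zeta-\zeta_*)+o\big(\tau+|\zeta-\zeta_*|^2\big),\qquad r\sim\tau+\min\{|\zeta-\zeta_*|^2,1\}.
\end{equation}
The second relation holds on all of $[0,T_*)\times\R^d$. In it, and in the rest of this proof, constants may depend on the solution. Set $x_*=(\varphi(T_*,\zeta_*),y_*)$.

\emph{Step 3: upper bounds.} We have $|x-x_*|\le C(\tau+|\zeta-\zeta_*|)$ and $|\nabla u|\le C/r$. With \eqref{rexp}, this gives the gradient bound in (i). Next we use
\begin{equation}\label{z-der}
Z_1\varphi=r^p,\qquad Z_1u=r^{p-1}w .
\end{equation}
Take two points with the same $y$, at bounded distance $l$, whose labels $z$ differ by $L$. By \eqref{rexp}, $l=\int r^pdz\ge C^{-1}\min\{L^{2p+1},L\}$, so $L\le Cl^{1/(2p+1)}$. By H\"older's inequality the increment of $u$ is at most
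\[
C\int r^{p-1}dz\le Cl^{1-1/p}L^{1/p}\le Cl^\gamma .
\]
Two arbitrary points at distance $l\le1$ are joined by a path in a leaf followed by a segment parallel to $e_1$, both of length $O(l)$. Since $u$ and $Z'u$ are bounded, (i) follows. Interpolating between $C^\gamma$ and $\|\nabla u\|_\infty\le C/\tau$ gives the upper bound in (ii).

\emph{Step 4: the profile.} Put $\Sigma_t(y)=\varphi(t,z_*,y)$ and $\zeta=\zeta_*+\tau^{1/2}(\sigma,\eta)$. The functions $\Sigma_t$ converge in $C^1_{\rm loc}$ because $\varphi$ and $\nu$ are continuous up to $T_*$. By \eqref{rexp} and \eqref{z-der}, locally uniformly in $(\sigma,\eta)$,
\[
\frac{\varphi(t,\zeta)-\Sigma_t(y)}{\tau^{p+1/2}}\to\int_0^\sigma(c+q)^pd\sigma',\qquad
\frac{u(t,\zeta)-u(t,z_*,y)}{\tau^{p-1/2}}\to w_*\int_0^\sigma(c+q)^{p-1}d\sigma' .
\]
The $\sigma$-derivative of the first quotient is bounded below, so the inverse functions converge as well. This proves (iv). Taking $(\sigma,\eta)=(1,0)$ gives the lower bound in (ii).

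Finally, $u(t)$ converges in the $x$ variables, by (i) and the convergence of $\varphi$ and $u$ in the $\zeta$ variables. We have $r(T_*,z,y_*)=(q(e_1)+o(1))(z-z_*)^2$. Integrating \eqref{z-der} from $z_*$ at $t=T_*$, $y=y_*$ gives (iii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $M$ be given by Lemma~\ref{datalem}, and fix $N\ge\max\{N_0(2M),d+200\}$. For small $\ve$, that lemma gives $\varphi_0$ such that $(u_0^\ve,\varphi_0)$ is an $(M,N,\ve)$-front with strict inequality in (F3). Keep $\ve$ and $\varphi_0$ fixed. All quantities in (F1)--(F4), including $T_0$, depend continuously on $u_0\in H^{N+1}$. Hence $(u_0,\varphi_0)$ is a $(2M,N,\ve)$-front for all $u_0\in H^\infty$ near $u_0^\ve$ in $H^{N+1}$, and we may assume that $T_0$ changes by at most $\ve^{3/2}$. Now apply Proposition~\ref{frontcusp}.
\end{proof}

\subsection{Proof of Theorem~\ref{generic}}

Equation \eqref{EP} is invariant under $u\mapsto\delta u(\delta t,x)$, which changes the foliation only by a rescaling of time. Take one of the data \eqref{data} with $v=0$ and $\ve$ small, and let $F_0$ be its positive multiple with lifespan $1$. Let $U$ be the solution with datum $\delta F_0$, with foliation $\varphi$ and lifespan $T=1/\delta$.

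By translation invariance we may translate $v_0$ instead of $F_0$. So let $v$ now denote the solution with datum $v_0(\cdot+x_0)$. It is bounded on $[0,T]$ in every $H^s$, uniformly in $x_0$. Constants below depend on $U$ and on these bounds, but not on $t$ or $x_0$.

\emph{Step 1: the superposition is a front at late times.} Integrating \eqref{Cb} and \eqref{Cc}, and using \eqref{Cd} and \eqref{Ce}, we find for $(U,\varphi)$ that
\begin{equation}\label{late}
|X|+|Z^2r|\le C,\quad |ZX|+|a^\perp|\le C\mu^{-1/2},\quad |Z^2X|+|Z^2g|\le C\mu^{-0.65},\quad E_k\le C_k\mu^{-A}.
\end{equation}
Replace $U$ by $U+v$ and keep $\varphi$. Then $X$ changes by $(v,0,0,r\partial_1v,Zv)$, $a$ changes by $\partial_1v$, and $g$ changes by $\frac12r\nu\cdot\partial_1v$. The coefficients of the vector fields $Z_i$ are $r^2$ and the components of $\nu$, and $Zr$ is bounded. So the pointwise bounds in \eqref{late} persist.

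The bound on $E_k$ persists too. Indeed, $\cZ^\alpha(v,r\nabla v)$ is a sum of terms, each a derivative $\nabla^mv$ times a bounded function times a product of $\cZ$-derivatives of $(\nu,\log r)$. If the product is empty, the $*$-norm of the term is $O(\mu^{-1})$. Otherwise it is $O(\mu^{-A})$, by \eqref{late} and Lemma~\ref{product}.

We claim that there is $M$ such that, for every $N>100A$ and all $t_1$ close enough to $T$, the pair $((U+v)(t_1),\varphi(t_1))$ is an $(M,N,\mu(t_1))$-front, with $E_k\le\frac12\mu(t_1)^{-N/100}$ in (F3). Conditions (F2) and (F3) follow from \eqref{late}. Condition (F1) follows from \eqref{Ca}, because $g$ has changed by $O(\mu)$ where $r=\mu$. In particular $T_0=O(\mu(t_1))$, so $T_0g\to0$ in $C^2$ as $t_1\to T$. Thus (F4) holds with a fixed small ball around $\zeta_*$, by Step 2 of Proposition~\ref{frontcusp}.

Fix $N$, and then $t_1$, so that Proposition~\ref{frontcusp} applies to $(2M,N,\mu(t_1))$-fronts. As in the proof of Theorem~\ref{main}, all smooth data in an $H^{N+1}$-ball around $(U+v)(t_1)$ form a cusp. The radius is independent of $x_0$, since for \eqref{EP} and fixed $\varphi$ the quantities $X,W,g,a^\perp$ are affine in $u$.

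\emph{Step 2: decoupling.} On $[0,t_1]$, the sum $U+v$ solves \eqref{sys} up to an error $\mathcal E$ that is bilinear in $U$ and $v$. Both trajectories are compact in every $H^s$. Approximating them by compactly supported functions shows that $\mathcal E\to0$ in $C([0,t_1];H^{N+1})$ as $|x_0|\to\infty$. Let $u$ be the solution with datum $(U+v)(0)$, and put $\mathsf e=\|u-U-v\|_{H^{N+1}}$. The usual energy estimate gives
\[
\dot{\mathsf e}\le C\|U+v\|_{H^{N+2}}\,\mathsf e+C\mathsf e^2+\|\mathcal E\|_{H^{N+1}},\qquad \mathsf e(0)=0 .
\]
For large $|x_0|$, therefore, $u$ exists on $[0,t_1]$ and $u(t_1)$ lies in the open ball of Step 1. By continuous dependence, $u(0)$ forms a stable cusp.

\emph{Step 3: genericity.} Let $\mathcal S\subset H^\infty$ be the open set of data forming a stable cusp. Letting $\delta\to0$ shows that every global datum lies in $\overline{\mathcal S}\setminus\mathcal S$. This set is closed and nowhere dense. \qed

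\section{Closure of the bootstrap assumptions}\label{sec4}

We now prove Proposition~\ref{Boot}, assuming \eqref{boot} on $[0,t_1]$. The order of the constants matters. The constant $K=K(M)$ is fixed in Section~\ref{last}. We write $C_0$ for constants depending only on $M$ and $K$, and $C_k$ for constants depending also on $k$. Constants implicit in $\lesssim$ may depend on $N$ as well. All of them may depend on the system, and $\ve_0$ is chosen last.

\subsection{Preliminary estimates}

\begin{lemma}\label{prelim}
The bounds \eqref{Ca} hold. For every $y$ and every interval $I$ of length at most one,
\begin{equation}\label{line}
\int_Ir^{-p}\,dx_1\le C_0 .
\end{equation}
Moreover, with Sobolev norms taken in $x$,
\begin{equation}\label{trace}
\|F\|_*\le C_0\|F\|_{H^1},\qquad \|F\|_{H^{-1}}\le C_0\|r^{p/2}F\|_{L^2(dx)} .
\end{equation}
\end{lemma}

\begin{proof}
Let $\zeta_0$ be the point in (F1), let $t>0$, and let $\zeta$ minimize $\widehat r(t)$. Since $\partial_t\widehat r=\widehat g$, \eqref{B2} gives
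\[
r_0(\zeta)+tg_0(\zeta)-\frac t{6M}\le\widehat r(t,\zeta)\le\widehat r(t,\zeta_0)\le\ve-\frac{5t}{6M}.
\]
As $r_0\ge\ve$, we get $g_0(\zeta)\le-2/(3M)$. Hence $\widehat g(\cdot,\zeta)\le-1/(2M)$ on $[0,t_1]$, and $\mu(t')\le\mu(t)-(t'-t)/(2M)$ for $t'>t$. In particular $t_1\le2M\ve$. Since $|g|\le C_0$, the function $\mu$ is Lipschitz and $|\widehat r-r_0|\le C_0\ve$. This proves \eqref{Ca}.

We have $r^{-p}dx_1=dz$. So the set $|z|\le M$ contributes at most $2M$ to \eqref{line}, and its complement at most $(2M)^p$. The one-dimensional Sobolev inequality on unit intervals now gives $\|r^{-p/2}F\|_{L^2(dx)}\le C_0\|F\|_{H^1}$. Since $p\ge2$ and $r\le K$, this implies the first bound in \eqref{trace}. The second follows by duality.
\end{proof}

By \eqref{Ca}, $t-t'\le2M\mu(t')$ for $t'\le t$. Changing variables from $t'$ to $\mu$ gives
\begin{equation}\label{ints}
\int_0^t\mu^{-\beta}dt'\lesssim\begin{cases}\ve^{1-\beta},&\beta<1,\\ \mu(t)^{1-\beta},&\beta>1,\end{cases}
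\qquad \int_0^t(t-t')\mu^{-\beta}dt'\lesssim\ve^{2-\beta}\quad(\beta<2).
\end{equation}

\subsection{The nonlocal term}

In this subsection time is fixed. Since no bound on $P$ has been assumed, we normalize it:
\[
H=(\mu P,\ \mu r\nabla P),\qquad \Lambda=1+\|H\|_\infty+\|\cZ H\|_\infty,\qquad Y=(W,H/\Lambda).
\]
A tilde denotes division by $\Lambda$, and $E_k^+=\sum_{|\alpha|=k}\|\cZ^\alpha Y\|_*$. By \eqref{B1}, $|\cZ Y|\le C_0$. All components of $Y$ are bounded by $C_0$, except $\log r$, which is bounded above.

We write $\mathsf c(W)$ or $\mathsf c(Y)$ for a smooth function that is bounded, with all its derivatives, on this range. Nonnegative powers of $r$ are such functions. For example,
\[
Q=r^{-2}\mathsf c(W),\qquad R=r^{-1-p/2}\mathsf c(W).
\]
For $|\alpha|=k\ge1$, let $\cO_\alpha$ denote any sum of the following:
\begin{itemize}
\item a term bounded pointwise by $C_0|\cZ^\alpha W|$;
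\item at most $C_k$ products $\cZ^{\beta_1}Y\cdots\cZ^{\beta_m}Y$ of components, with $m\ge2$, $|\beta_i|\ge1$ and $\sum|\beta_i|=k$, and with coefficients bounded by $C_k$.
\end{itemize}
The chain rule and Lemma~\ref{product} give, for each fixed $j$,
\begin{equation}\label{chain}
\cZ^\alpha\big(r^{-j}\mathsf c(W)\big)=r^{-j}\cO_\alpha,\qquad
\|\cO_\alpha\|_*\le\mathsf E_\alpha:=C_0\|\cZ^\alpha W\|_*+C_k\sum_{1\le i<k}E_i^+ .
\end{equation}
It is essential that the first constant is independent of $k$. This is so because, in Leibniz' rule, a term with all derivatives on one factor has coefficient one.

\begin{lemma}\label{elliptic}
For every $k\ge1$ we have $E_k^+\le C_0E_k+C_k\sum_{1\le i<k}E_i$, with constants independent of $\Lambda$.
\end{lemma}

\begin{proof}
Let $|\alpha|=k$, $\Pi=\nabla\widetilde P$ and $P_\alpha=\cZ^\alpha\widetilde P$. We argue row by row. For a vector field $F$ define $F^\alpha$ by
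\[
F^\alpha\cdot\nu=\cZ^\alpha(F\cdot\nu),\qquad F_j^\alpha=h^{-1}\cZ^\alpha(hF_j)\quad(j\ge2).
\]
By \eqref{frame}, $\dv F^\alpha=h^{-1}\cZ^\alpha(h\dv F)$. Apply this to the equation $\dv(\Pi+\widetilde Q)=\widetilde P-\widetilde R$. We obtain
\begin{equation}\label{comm}
(1-\Delta)P_\alpha=\dv\big(\Pi^\alpha-\nabla P_\alpha+\widetilde Q^\alpha\big)+h^{-1}\cZ^\alpha(h\widetilde R)-\big(h^{-1}\cZ^\alpha(h\widetilde P)-P_\alpha\big).
\end{equation}
Since the $Z_i$ commute,
\[
\partial_1P_\alpha=h^{-1}\cZ^\alpha(h\Pi_1),\qquad(\partial_j-\nu_j\partial_1)P_\alpha=\cZ^\alpha(\Pi_j-\nu_j\Pi_1)\quad(j\ge2).
\]
Thus in every term of $\nabla P_\alpha-\cZ^\alpha\Pi$ and of $\Pi^\alpha-\cZ^\alpha\Pi$, at least one derivative falls on $\nu$ or $\log r$. The functions $\mu r\Pi$ and $\mu\widetilde P$ are components of $Y$. Therefore
\begin{align*}
\nabla P_\alpha-\cZ^\alpha\Pi&=(\mu r)^{-1}\cO_\alpha,&\widetilde Q^\alpha&=r^{-2}\cO_\alpha,\\
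\Pi^\alpha-\cZ^\alpha\Pi&=(\mu r)^{-1}\cO_\alpha,&h^{-1}\cZ^\alpha(h\widetilde R)&=r^{-1-p/2}\cO_\alpha,\\
h^{-1}\cZ^\alpha(h\widetilde P)-P_\alpha&=\mu^{-1}\cO_\alpha,&\cZ^\alpha(\mu r\Pi)-\mu r\cZ^\alpha\Pi&=\cO_\alpha .
\end{align*}
By \eqref{chain}, \eqref{trace} and $\mu\le r\le K$, the right side of \eqref{comm} has $H^{-1}$ norm at most $C_0\mu^{-1}\mathsf E_\alpha$. Hence
\[
\mu\|P_\alpha\|_{H^1}+\mu\|\cZ^\alpha\Pi\|_{L^2(dx)}\le C_0\mathsf E_\alpha .
\]
The first bound in \eqref{trace} and the last of the six identities give $\|\cZ^\alpha\widetilde H\|_*\le C_0\mathsf E_\alpha$. Sum over $\alpha$ and use induction on $k$.
\end{proof}

Call a function \emph{admissible} if it is a finite sum of terms $\mu^{-i}r^{-j}\mathsf c(Y)$ with $i,j\ge0$ and $i+j\le2$. Put $N_1=N-d$. We take $N_0$ so large that, for $N\ge N_0$,
\[
N_1\ge200,\qquad \frac d4+\frac{p-2}2+\frac N{50}\le0.03\,(N_1-1).
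\]

\begin{lemma}\label{interp}
If $F$ is admissible, then $|Z^{N_1}F|\lesssim\mu^{-2-0.53N_1}$. If in addition $|F|\lesssim\mu^{-\beta}$ with $\beta\ge0$, then $|Z^jF|\lesssim\mu^{-\beta-0.54j}$ for $j=1,2$.
\end{lemma}

\begin{proof}
We have $\|\cdot\|_{L^2(d\zeta)}\le\mu^{-(p-2)/2}\|\cdot\|_*$. By \eqref{B3}, Lemma~\ref{elliptic} and Sobolev embedding in the variable $\zeta/\mu^{1/2}$,
\[
\|\cZ^{N_1}Y\|_\infty\lesssim\mu^{-\frac d4-\frac{p-2}2-\frac N{50}}\le\mu^{-0.03(N_1-1)} .
\]
Recall the Landau--Kolmogorov inequality $\|Z^jF\|_\infty\lesssim\|F\|_\infty^{1-j/m}\|Z^mF\|_\infty^{j/m}$. Applied to the bounded function $\cZ Y$, it gives $|Z^jY|\lesssim\mu^{-0.53j}$ for $1\le j\le N_1$. The chain rule yields the first claim. A second application yields the other, since $2/N_1\le0.01$.
\end{proof}

The next lemma is the central estimate.

\begin{lemma}[Localization]\label{local}
We have $\Lambda\le C_0$, $|P|\lesssim\log(1/\mu)$, $|ZP|\lesssim\mu^{-\theta}$, and
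\begin{equation}\label{loc}
\nabla P=-|\nu|^{-2}(Q\nu)\otimes\nu+\cR,\qquad|\cR|\lesssim\mu^{-\theta}.
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1: the size of $P$.} Since $p\ge2$, we have $|Q|+|R|\lesssim r^{-p}$. The kernel of $(1-\Delta)^{-1}$ and its gradient are bounded by $C|x|^{1-d}e^{-|x|/2}$. If $d=1$, then \eqref{line} gives $|P|\lesssim1$.

If $d\ge2$, split the kernel at $|y|=\mu^{2p}$. On the inner part use $r^{-p}\le\mu^{-p}$ and $|x|^{1-d}\le|x_1|^{-1/2}|y|^{3/2-d}$. The contribution is $\lesssim\mu^{-p}(\mu^{2p})^{1/2}=1$. On the outer part bound the kernel by $C|y|^{1-d}e^{-|y|/4}e^{-|x_1|/4}$ and integrate first in $x_1$, using \eqref{line}. The contribution is $\lesssim\log(1/\mu)$.

In particular $|\widetilde P|\lesssim\mu^{-0.01}$, and Lemma~\ref{interp} gives $|Z\widetilde P|\lesssim\mu^{-\theta}$.

\emph{Step 2: the flux through a leaf.} We claim that the admissible function
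\[
S:=(\nabla\widetilde P+\widetilde Q)\nu
\]
satisfies $|S|\lesssim\mu^{-\theta}$. Fix $(z,y_0)$ and let $\delta=\mu^{0.54}$. Choose $\kappa\in C_c^\infty(\R^{d-1})$, supported in the unit ball, with integral one and vanishing moments of orders $1,\dots,N_1-1$. Choose $\chi_1\in C_c^\infty(\R)$ equal to one on $[-K,K]$. Put
\[
\chi(x)=\delta^{1-d}\kappa\Big(\frac{y-y_0}\delta\Big)\chi_1\Big(\frac{x_1-\varphi(z,y_0)}\delta\Big),
\]
with $\kappa=1$ if $d=1$. Since $|\nu|\le K$, the last factor equals one on the part of the leaf $x_1=\varphi(z,y)$ where $|y-y_0|\le\delta$. The equation for $P$ gives
\[
\dv\big(\chi(\nabla\widetilde P+\widetilde Q)-\widetilde P\otimes\nabla\chi\big)=\chi(\widetilde P-\widetilde R)+\widetilde Q\nabla\chi-\widetilde P\Delta\chi .
\]
Integrating over $\{x_1<\varphi(z,y)\}$, we find
\[
\int\delta^{1-d}\kappa\Big(\frac{y-y_0}\delta\Big)S(z,y)\,dy
=\int_{x_1=\varphi}\widetilde P\,(\nu\cdot\nabla\chi)\,dy+\int_{x_1<\varphi}\big(\chi(\widetilde P-\widetilde R)+\widetilde Q\nabla\chi-\widetilde P\Delta\chi\big)dx .
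\]
Here $|\nabla^j\chi|\lesssim\delta^{1-d-j}$, and $\chi$ is supported in a box of side $O(\delta)$. By \eqref{line}, the integral of $|Q|+|R|$ over this box is $\lesssim\delta^{d-1}$. So the right side is $\lesssim\delta^{-1}(1+\|\widetilde P\|_\infty)\lesssim\mu^{-\theta}$. By Taylor's formula and Lemma~\ref{interp}, the left side differs from $S(z,y_0)$ by
\[
\lesssim\delta^{N_1}\mu^{-2-0.53N_1}=\mu^{0.01N_1-2}\le1 .
\]
This proves the claim.

\emph{Step 3: removing the normalization.} From $\nabla=\nu\partial_1+Z'$ we obtain
\[
\widetilde{\cR}=|\nu|^{-2}\big(S-(Z'\widetilde P)\nu\big)\otimes\nu+Z'\widetilde P .
\]
Thus $|\widetilde\cR|\lesssim\mu^{-\theta}$. Since $\widetilde\cR$ is admissible, also $|Z\widetilde\cR|\lesssim\mu^{-2\theta}$. Now write
\[
\mu r\nabla P=-\frac\mu r\,|\nu|^{-2}(r^2Q\nu)\otimes\nu+\mu r\cR .
\]
By \eqref{B1}, the first term and its $\cZ$-derivatives of order one are bounded by $C_0$. The functions $\mu r\cR$ and $\mu P$, and their $\cZ$-derivatives of order one, are $\lesssim\mu^{0.4}\Lambda$. Hence $\Lambda\le C_0+C(M,N)\ve^{0.4}\Lambda$. For small $\ve$ this gives $\Lambda\le2C_0$, and the lemma follows.
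\end{proof}

\subsection{The energy estimate}

\begin{lemma}\label{energy}
There is $A=A(M,K)$ such that \eqref{Ce} holds. If $N\ge100A$ and $\ve$ is small, then \eqref{B3} holds with half its right-hand side.
\end{lemma}

\begin{proof}
By \eqref{evol},
\[
DW=r^{-1}\mathsf c(W)-\mu^{-1}(\mu P,0,0,\mu r\nabla P).
\]
For $|\alpha|=k$ we have
\[
DZ^\alpha W=Z^\alpha DW-\sum_{0\ne\beta\le\alpha}\binom\alpha\beta(Z^\beta V\cdot Z')Z^{\alpha-\beta}W .
\]
Multiply by $\mu^{k/2}$. Since $|Zu|\le K$, the terms with $|\beta|=1$ have $*$-norm at most $C_kE_k$. Since $ZV=r^{-1}\mathsf c(W)$, the terms with $|\beta|\ge2$ are $r^{-1}$ times products of the second kind in $\cO_\alpha$. The term $\cZ^\alpha DW$ is bounded by \eqref{chain} and Lemma~\ref{elliptic}, where now $\Lambda\le C_0$.

For any function $F$,
\[
\frac d{dt}\|F\|_*^2=\int\Big(2F\cdot DF+\big(\dv V-2g/r\big)|F|^2\Big)r^{-2}dx,\qquad |\dv V-2g/r|\le C_0\mu^{-1}.
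\]
The factor $\mu^{k/2}$ in $E_k$ is decreasing. We conclude that, almost everywhere,
\[
\dot E_k\le(C_0\mu^{-1}+C_k)E_k+C_k\mu^{-1}\sum_{i<k}E_i .
\]
Put $A=2M(C_0+1)$. By \eqref{Ca}, the function $J_k=e^{-C_kt}\mu^AE_k$ satisfies
\[
\mu\dot J_k\le-J_k+C_k\sum_{i<k}\mu^AE_i .
\]
Hence $J_k\le\max\{J_k(0),\,C_k\sup_t\sum_{i<k}\mu^AE_i\}$. As $t_1\le1$, induction on $k$ gives \eqref{Ce}. For $k\le N$, (F3) and $\mu\le\ve$ now give $E_k\lesssim\ve^A\mu^{-A-N/100}\le\ve^A\mu^{-N/50}$.
\end{proof}

\subsection{Pointwise estimates}\label{last}

\begin{lemma}\label{low}
We have $|a^\perp|\lesssim\mu^{-1/2}$, and $|Z^jDX|+|Z^jDg|\lesssim\mu^{-(j+1)\theta}$ for $j=0,1,2$.
\end{lemma}

\begin{proof}
Recall that $\nabla u=a\otimes\nu+Z'u$, where $Z'u$ is bounded and $|a|\lesssim r^{-1}$. The first columns of the last equation in \eqref{evol} and of \eqref{loc} give
\begin{equation}\label{ric}
Da=\Gamma(a)+O(r^{-1}+\mu^{-\theta}).
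\end{equation}
Let $\pi(u,\nu)$ be the orthogonal projection onto $\omega^\perp$. By \eqref{struct}, $\pi\Gamma(a)=0$. By \eqref{evol} and Lemma~\ref{local}, $|D\pi|\lesssim\log(1/\mu)$. Therefore
\[
|Da^\perp|\lesssim\mu^{-1}\log(1/\mu)\lesssim\mu^{-3/2}.
\]
The bound on $a^\perp$ follows from (F2) and \eqref{ints}.

Next, \eqref{ric} and $Dr=\frac1pr\,\ell\cdot a$ give
\[
Dw=r\Big(\Gamma(a)+\frac1p(\ell\cdot a)a\Big)+O(\mu^{-\theta}).
\]
By \eqref{struct}, the quadratic map in parentheses vanishes on $\R\omega$. It is therefore $O(|a||a^\perp|)$. Since $r|a|\le K$, we get $|Dw|\lesssim\mu^{-\theta}$.

The other components of $DX$ obey the same bound, by \eqref{evol} and Lemma~\ref{local}. So does $Dg$, since $g$ is a smooth function of $(u,\nu,w)$. By \eqref{evol} and $\Lambda\le C_0$, both $DX$ and $Dg$ are admissible. Lemma~\ref{interp} completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Boot}]
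By \eqref{B1}, $|ZV|\lesssim1$ and $|Z^2V|\lesssim\mu^{-1/2}$. Differentiating the equation of the flow and using Gronwall's inequality gives the bounds on $\Psi$ in \eqref{Cb}. In particular $|Z\Psi-I|\lesssim\ve$ and $|Z^2\Psi|\lesssim\ve^{1/2}$. Since $\partial_t\widehat X=\widehat{DX}$ and $\partial_t^2\widehat r=\widehat{Dg}$, Lemma~\ref{low} gives \eqref{Cc}. Then \eqref{taylor} and \eqref{ints} give \eqref{Cd}.

Integrating \eqref{Cc} once, we find
\[
|\widehat X-X_0|+|\widehat g-g_0|\lesssim\ve^{0.45},\qquad \mu^{1/2}|Z\widehat X-ZX_0|\lesssim\mu^{0.4}.
\]
For small $\ve$ this improves \eqref{B2}. With (F2) it also gives $|X|+|\cZ X|\le2M+1$.

By (F2), \eqref{Cd} and $t\le2M\ve$, we have $|Z^2\widehat r\,|\le M_1:=M+2M^2+1$. A nonnegative function on $\R^d$ with Hessian bounded by $M_1$ satisfies $|Z\widehat r\,|^2\le2M_1\widehat r$, by Taylor's formula. Since $r\ge\mu$, it follows that $|\cZ\log r|\le2\sqrt{2M_1}$.

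Thus \eqref{B1} holds with half its right-hand side if
\[
K=2\big(2M+1+2\sqrt{2M_1}\big).
\]
At $t=0$ the same bounds follow directly from (F2), and \eqref{B3} follows from (F3). Lemmas~\ref{prelim}, \ref{energy} and \ref{low} give the remaining assertions. The constants have been chosen in the order $M$, $K$, $A$, $N$, $\ve_0$.
\end{proof}

\section{Appendix}

\subsection{A product estimate}

The following is the classical Gagliardo--Nirenberg--Moser argument, with a weight.

\begin{lemma}\label{product}
Suppose that $ZY\in H^\infty$ and $|\cZ Y|+|\cZ\log r|\le C_0$. If $m\ge2$, $|\beta_i|\ge1$ and $\sum|\beta_i|=k$, then
\[
\big\||\cZ^{\beta_1}Y|\cdots|\cZ^{\beta_m}Y|\big\|_*\le C_k\sum_{1\le|\beta|<k}\|\cZ^\beta Y\|_* .
\]
\end{lemma}

\begin{proof}
The norm $\|\cdot\|_*$ is the $L^2$ norm of the measure $d\lambda=r^{p-2}d\zeta$. Put $F=\cZ Y$ and $L=k-m$. The case $L=0$ is immediate. For $L\ge1$ and $0\le j\le L$, let
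\[
n_j=\max_{|\beta|\le j}\|\cZ^\beta F\|_{L^{2L/j}(\lambda)} .
\]
We claim that $n_j^2\le C_kn_{j-1}n_{j+1}$ for $0<j<L$. For the term with $\beta=0$ this is H\"older's inequality. Otherwise write a component of $\cZ^\beta F$ as $\cZ_iF_1$, and let $b=2L/j$. Integration by parts and the bound on $\cZ\log r$ give
\[
\int|\cZ_iF_1|^bd\lambda\le C_k\int|F_1||\cZ_iF_1|^{b-2}\big(|\cZ_i^2F_1|+|\cZ_iF_1|\big)d\lambda\le C_k\,n_{j-1}\|\cZ_iF_1\|_{L^b(\lambda)}^{b-2}\,n_{j+1}.
\]
This proves the claim, and hence $n_j\le C_kn_0^{1-j/L}n_L^{j/L}$. By H\"older's inequality the norm of the product is at most $C_kn_0^{m-1}n_L$. Finally, $n_L$ involves between $1$ and $L+1\le k-1$ derivatives of $Y$.
\end{proof}

\subsection{Admissible initial data}

\begin{lemma}\label{datalem}
There is $M=M(v,f)$ with the following property. For every $N>100$ and all small $\ve$, there is $\varphi_0$ such that $(u_0^\ve,\varphi_0)$ is an $(M,N,\ve)$-front with strict inequality in (F3). Moreover $T_0=p\ve/\max(-\partial_1f)+O(\ve^{3/2})$.
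\end{lemma}

\begin{proof}
\emph{The foliation.} Let $f$ be supported in the open ball $B_L$ about the origin. Choose a smooth $b\ge0$ that vanishes on $B_L$ and equals $|\zeta|^2$ outside $B_{2L}$. Choose $\chi\in C_c^\infty(B_1;[0,1])$ equal to one on $B_{1/2}$. Put
\[
\bar r=\chi\,\ve\big(1+b(\zeta/\ve^{1/2})\big)+1-\chi .
\]
For small $\ve$ we have $\ve\le\bar r\le2$ and $|Z^j\bar r|\le C_j\bar r^{1-j/2}$. Also $\bar r=\ve$ on $B_\ve':=\{|\zeta|\le L\ve^{1/2}\}$. Fix $\chi_1\in C_c^\infty(\R)$ with $\chi_1=1$ on $[-1,1]$ and $|\chi_1'|\le2^{-p-1}$, and set
\[
\varphi_0(z,y)=z+\chi_1(z)\int_0^z\big(\bar r^p(z',y)-1\big)dz' .
\]
Then $\varphi_0-z$ is supported in a fixed compact set. We have $r=\bar r$ for $|z|\le1$, and $\frac12\le h\le\frac32$ for $|z|\ge1$. Since $|Z^j(\bar r^p)|\le C_j(1+\ve^{1-j/2})$, the Hessian $Z^2r$ is bounded uniformly in $\ve$. So are $\nu$ and all the derivatives $\cZ^j\nu$, $\cZ^j\log r$ with $j\ge1$.

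\emph{Conditions (F2) and (F3).} On $B'_\ve$ we have $\varphi_0=\ve^pz$ and $\nu=e_1$, and the image of $B_\ve'$ contains the support of the pulse. Hence, on all of $\R^d$,
\[
u_0^\ve=v+\ve^{p-\frac12}f(\zeta/\ve^{1/2})\,\omega_0,\qquad w=r\partial_1v+(\partial_1f)(\zeta/\ve^{1/2})\,\omega_0 .
\]
It follows that $X$, $g$ and their $\cZ$-derivatives of each order are bounded uniformly in $\ve$. The same holds for the $\cZ$-derivatives of $W$ of positive order. Outside a fixed compact set, $W=(v,e_1,0,\nabla v)$. Thus $E_k\le C_k\ve^{-1}$, which gives (F3).

On $B_\ve'$ we have $|u_0^\ve-v(0)|\le C\ve^{1/2}$, so the component of $\omega_0$ orthogonal to $\omega(u_0^\ve,\nu)$ is $O(\ve^{1/2})$. Outside $B_\ve'$ we have $a=\partial_1v$. Hence $|a^\perp|\le C\ve^{-1/2}$, and (F2) holds.

\emph{Conditions (F1) and (F4).} Outside $B_\ve'$ we have $g=O(r)$. So $r+tg\ge r/2\ge\ve/2$ there whenever $t=O(\ve)$. On $B_\ve'$, in the variable $\zeta'=\zeta/\ve^{1/2}$,
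\[
r=\ve,\qquad g=\tfrac1p\,\partial_1f(\zeta')+O(\ve^{1/2})\quad\text{in }C^2(B_L).
\]
The minimum of $\partial_1f$ is negative, because $f$ is nonzero and compactly supported. This gives (F1) and the formula for $T_0$. The minimum is unique and nondegenerate, so (F4) holds when $B$ is, in the variable $\zeta'$, a fixed small ball around the minimum point.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Al} S. Alinhac, \textit{Blowup of small data solutions for a quasilinear wave equation in two space dimensions}, Ann. of Math. 149, 97--127 (1999).

\bibitem{ACHS} S.J. Armstrong, G. Chen, T. Huang, and Y. Shen, \textit{Regularity of structurally stable cusp singularities for two families of quasilinear wave-type equations}, arXiv:2609.12926 (2026).

\bibitem{BPV} M. Bauer, S.C. Preston, and J. Valletta, \textit{Liouville comparison theory for breakdown of Euler--Arnold equations}, arXiv:2306.09748 (2023).

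\bibitem{BC} A. Bressan and A. Constantin, \textit{Global conservative solutions of the Camassa--Holm equation}, Arch. Ration. Mech. Anal. 183, 215--239 (2007).

\bibitem{BSV} T. Buckmaster, S. Shkoller, and V. Vicol, \textit{Formation of point shocks for 3D compressible Euler}, Comm. Pure Appl. Math. 76, 2073--2191 (2023).

\bibitem{CL} D. Chae and J.-G. Liu, \textit{Blow-up, zero $\alpha$ limit and the Liouville type theorem for the Euler--Poincar\'e equations}, Comm. Math. Phys. 314, 671--687 (2012).

\bibitem{Che} J.-Y. Chemin, \textit{Persistance de structures g\'eom\'etriques dans les fluides incompressibles bidimensionnels}, Ann. Sci. \'Ecole Norm. Sup. 26, 517--542 (1993).

\bibitem{Chr} D. Christodoulou, \textit{The Formation of Shocks in 3-Dimensional Fluids}, European Mathematical Society (2007).

\bibitem{HLY} Z. He, W. Luo, and Z. Yin, \textit{Generic singularity behavior of conservative solutions to the Novikov equation}, arXiv:2308.04107 (2023).

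\bibitem{HMR} D.D. Holm, J.E. Marsden, and T.S. Ratiu, \textit{The Euler--Poincar\'e equations and semidirect products with applications to continuum theories}, Adv. Math. 137, 1--81 (1998).

\bibitem{HS} J.K. Hunter and R. Saxton, \textit{Dynamics of director fields}, SIAM J. Appl. Math. 51, 1498--1521 (1991).

\bibitem{KKKS} Y. Kim, D. Koo, B. Kwon, and W. Shim, \textit{Stable $C^{7/9}$ cusp formation for the Novikov equation}, arXiv:2608.29236 (2026).

\bibitem{KK} Y. Kim and B. Kwon, \textit{Emergence of cuspons through wave breaking}, arXiv:2610.01109 (2026).

\bibitem{KKS} Y. Kim, B. Kwon, and W. Shim, \textit{Self-similar cusp formation in a large class of nonlocal transport equations}, arXiv:2611.15174 (2026).

\bibitem{KKY} Y. Kim, B. Kwon, and J. Yoon, \textit{Sharp regularity of gradient blow-up solutions in the Camassa--Holm equation}, arXiv:2412.00558 (2024).

\bibitem{LYZ} D. Li, X. Yu, and Z. Zhai, \textit{On the Euler--Poincar\'e equation with non-zero dispersion}, Arch. Ration. Mech. Anal. 210, 955--974 (2013).

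\bibitem{LLY} S. Liu, Z. Luo, and Z. Yin, \textit{A characterization of wave breaking for the Novikov equation on the real line in terms of the initial momentum}, arXiv:2612.12294 (2026).

\bibitem{LuYZ} W. Luo, Z. Yin, and P. Zheng, \textit{Blow-up phenomena and ill-posedness for the 2D Euler--Poincar\'e equations}, arXiv:2611.29927 (2026).

\end{thebibliography}
\end{document}
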